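\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}{Example}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1:} }{\hfill$\Box$\par\medskip}

\def\zA{{\mathbb A}}
\def\zB{{\mathbb B}}
\def\zZ{{\mathbb Z}}
\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\bc{{\bf c}}
\def\bbf{{\bf f}}
\def\bh{{\bf h}}
\def\bu{{\bf u}}
\def\bz{{\bf z}}
\def\one{{\bf 1}}
\def\two{{\bf 2}}
\def\five{{\bf 5}}
\def\CSP{{\rm CSP}}
\def\pr{{\rm pr}}
\def\Sg#1{{\sf Sg}(#1)}
\let\sse=\subseteq
\let\ve=\varepsilon
\let\vf=\varphi

\begin{document}

\title{Edges of finite algebras, contractions,\\ and testing assignments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the finite constraint languages for which a sublinear number of queries
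suffices to tell a satisfying assignment from one that is far from satisfying. This
answers a question of Chen, Valeriote, and Yoshida. If the idempotent polymorphisms of
the language generate a variety omitting types \one, \two, and \five, then
$O(n^{1-\gamma})$ nonadaptive queries suffice, with one-sided error, for some $\gamma>0$.
Otherwise $\Omega(n)$ queries are needed, even by adaptive testers with two-sided error.
Sublinear testers were previously known for languages with a near-unanimity polymorphism,
a strictly smaller class.

The proof uses edges that resemble the thin edges of [A.~Bulatov, \emph{Graphs of finite algebras, edges,
and connectivity}, 2016]. An assignment that passes the test is repaired by contracting
such edges in a bounded number of rounds.
\end{abstract}

\section{Introduction}

Suppose that an instance of the Constraint Satisfaction Problem (CSP) with $n$ variables
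is known in full, while an assignment to its variables can only be read one value at a
time. How many values must be read to distinguish a solution from an assignment that is
far from all solutions? The answer depends on the constraints allowed. Fischer et
al.~\cite{FLNRRS} showed that $O(\sqrt n)$ queries suffice for 2-SAT. Ben-Sasson, Harsha,
and Raskhodnikova~\cite{BHR} showed that linear equations and 3-SAT require $\Omega(n)$.
Bhattacharyya and Yoshida~\cite{BY} then classified all Boolean languages, proving in
particular that Horn-SAT requires $\Omega(n)$ queries.

Over larger domains, a near-unanimity polymorphism yields a sublinear
tester~\cite{BY,CVY}. Chen, Valeriote, and Yoshida~\cite{CVY} characterized the languages
testable with a constant number of queries, and obtained a linear lower bound in the
presence of type \one\ or \two. They also studied a variant in which the instance has
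existentially quantified variables that cannot be queried. In that variant a
near-unanimity polymorphism is necessary and sufficient for sublinear testing with
one-sided error. For the CSP itself they left the characterization of sublinear
testability open.

In this paper we give this characterization (Theorem~\ref{the:main}). The dividing line
is not near-unanimity: linear equations and Horn-SAT are the only obstacles. When neither
can be simulated, it is enough to read $O(n^{1-\gamma})$ random values and check whether
they extend to a solution. The exponent $\gamma$ depends on the language, and we make no
attempt to optimize it. The upper bound is the new part of the theorem. The lower bound
follows the methods of \cite{BHR,BY,CVY}, and we include a proof for completeness.

Our terminology comes from Bulatov~\cite{Bul}, who studies an algebra through its
\emph{edges}, the pairs of elements on which, modulo a congruence, a term operation is
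semilattice, majority, or affine. He replaces them by oriented \emph{thin} edges, on which
part of this behavior holds exactly. Here the two obstacles are the edges that are nothing
but semilattice or nothing but affine. In their absence we find thin edges of a
majority-like kind, witnessed by an operation that satisfies near-unanimity identities in
all but its first argument. Such an edge can be contracted by a polynomial on one set of
variables without changing the given assignment on another. After boundedly many rounds
of contraction we obtain a solution close to the assignment. We borrow minimal idempotents from tame
congruence theory~\cite{HM}, the interpolation argument of Baker and Pixley~\cite{BP}, and
Mar\'oti's idea of shrinking the domains of an instance by polynomial
retractions~\cite{Mar}.

\section{Preliminaries}

For universal algebra and tame congruence theory we refer to~\cite{HM}. The subalgebra
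generated by a set $X$ is written $\Sg X$. Elements of $A^V$ are called
\emph{assignments} and are set in boldface. The value of $\bc$ at $v$ is $\bc[v]$, and
$\pr_T$ denotes restriction to $T\sse V$.

A \emph{language} $\Gamma$ is a finite set of relations on a finite set $A$. Its algebra
$\zA_\Gamma$ has universe $A$, and its operations are the idempotent operations that
preserve every relation of $\Gamma$. We do not assume that $\Gamma$ is a core or contains
equality. An instance of $\CSP(\Gamma)$ consists of a set $V$ of $n$ variables, a set of
constraints $R(v_1,\dots,v_t)$ with $R\in\Gamma$, and weights $w(v)\ge0$ that sum to~1.
Its solutions form a subuniverse of $\zA_\Gamma^V$. An assignment $\bbf$ is
\emph{$\ve$-far} if it differs from every solution on a set of weight at least $\ve$.

A \emph{tester} is a randomized algorithm that is given the instance and $\ve$, and may
query values of $\bbf$. It must accept solutions and reject $\ve$-far assignments, each
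with probability at least $2/3$. It is \emph{one-sided} if it always accepts solutions,
and \emph{nonadaptive} if its queries do not depend on the answers. This is the model
of~\cite{BY,CVY}.

We use the Chernoff bound in the following form: a sum of independent indicators with
expectation at least $\mu$ is at most $\mu/2$ with probability at most $\exp(-\mu/8)$.

\section{Thick edges}

\subsection{Pure edges}

Let $\zA$ be a finite idempotent algebra. We call a pair $ab$ a \emph{pure edge} if
$\zB=\Sg{a,b}$ has a congruence $\theta$ separating $a$ from $b$ such that one of the
following holds.
\begin{itemize}
\item The set $\zB/\theta$ can be identified with $\{0,1\}$ so that every operation is the
meet of some of its variables. The edge is then \emph{pure semilattice}. This includes the
case when all the operations are projections.
\item The set $\zB/\theta$ can be made a vector space over $\zZ_p$, $p$ prime, so that
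every operation is a linear map. The edge is then \emph{pure affine}.
\end{itemize}
Thus, where an edge in the sense of~\cite{Bul} has some operation of a given kind, a pure
edge has no others.

\begin{theorem}\label{the:main}
Let $\Gamma$ be a language.\\[1mm]
(1) If $\zA_\Gamma$ has no pure edge, then there is $\gamma>0$ such that $\CSP(\Gamma)$
has a nonadaptive one-sided tester making $O(n^{1-\gamma}+\ve^{-2})$ queries.\\[1mm]
(2) If $\zA_\Gamma$ has a pure edge, then for some fixed $\ve>0$ every tester for
$\CSP(\Gamma)$ makes $\Omega(n)$ queries, even on instances with $O(n)$ constraints.
\end{theorem}

By~\cite{CVY}, a number of queries independent of $n$ suffices if and only if $\Gamma$ has
both a majority and a Mal'tsev polymorphism. Hence we obtain a trichotomy.

\begin{corollary}
If $\Gamma$ has a majority and a Mal'tsev polymorphism, then $\CSP(\Gamma)$ is testable
with a constant number of queries. If $\zA_\Gamma$ has a pure edge, then linearly many
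queries are needed. In all other cases $O(n^{1-\gamma})$ queries suffice for every fixed
$\ve$, but $\CSP(\Gamma)$ is not testable with a constant number of queries.
\end{corollary}

Part~(2) of the theorem is proved in Section~\ref{sec:lower}, and part~(1) in
Sections~\ref{sec:thin} and~\ref{sec:sampling}. We first express the absence of pure edges
by identities. If the variety generated by $\zA$ admits one of the types \one, \two,
\five, then some strictly simple quotient of a subalgebra of $\zA$ has one of these
types~\cite{Val}. Such an algebra is term equivalent to a 2-element set, the idempotent
reduct of a simple module, or a 2-element semilattice~\cite{Sze}. It is generated by any
two of its elements, and so it gives a pure edge. Conversely, a pure edge clearly
introduces one of these types. Finally, a locally finite variety omits types \one, \two,
\five\ if and only if the congruence lattices of its finite members are join
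semidistributive \cite[Theorem~9.11]{HM}. This means that
$\alpha\vee\beta=\alpha\vee\beta'$ implies
$\alpha\vee\beta=\alpha\vee(\beta\wedge\beta')$. The next lemma is a form of the known
term condition for this property, see~\cite{HM,KK}.

\begin{lemma}\label{lem:chain}
If $\zA$ has no pure edge, then it has ternary term operations $d_0,\dots,d_\ell$ such
that $d_0(x,y,z)=x$, $d_\ell(x,y,z)=z$, and for every $i<\ell$ at least two of the
following identities hold:
\begin{align*}
d_i(x,x,y)&=d_{i+1}(x,x,y),\\
d_i(x,y,x)&=d_{i+1}(x,y,x),\\
d_i(x,y,y)&=d_{i+1}(x,y,y).
\end{align*}
\end{lemma}

\begin{proof}
In the free algebra on $x,y,z$, which is finite, let $\theta_1,\theta_2,\theta_3$ be the
congruences generated by $(x,y)$, $(x,z)$, and $(y,z)$. Any two of them have the same join
$\theta$. Hence
$\theta=\theta_1\vee(\theta_2\wedge\theta_3)=\theta_2\vee(\theta_1\wedge\theta_3)$.
For $\mu=(\theta_2\wedge\theta_3)\vee(\theta_1\wedge\theta_3)$ we get
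$\mu\vee\theta_1=\mu\vee\theta_2=\theta$, and so $\theta=\mu\vee(\theta_1\wedge\theta_2)$.
Therefore $x$ is joined to $z$ by a sequence of terms in which each consecutive pair
belongs to two of the three congruences.
\end{proof}

\begin{example}\rm
Let $A=\{0,1,2,3\}$, and let $\Gamma$ consist of the relation
\[
R=\{(x,y,z)\in\{2,3\}\times\{0,1\}^2\mid x=2\text{ or }y\le z\}.
\]
The sets $\{0,1\}$ and $\{2,3\}$ are subalgebras. The values of a polymorphism on tuples
that meet both sets are unrestricted. Hence $\zA_\Gamma$ is simple and is generated by any
other pair of distinct elements. One polymorphism is the majority operation on $\{0,1\}$
and the minimum on $\{2,3\}$. Another is the first projection on $\{0,1\}$ and
$\min(x,\max(y,z))$ on $\{2,3\}$. So there is no pure edge. On the other hand, the formula
\[
\exists y_1\dots y_{m-1}\ \bigl(R(x_1,1,y_1)\wedge R(x_2,y_1,y_2)\wedge\dots\wedge
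R(x_m,y_{m-1},0)\bigr)
\]
defines $\{2,3\}^m\setminus\{(3,\dots,3)\}$, which no $m$-ary near-unanimity operation
preserves. Thus Theorem~\ref{the:main}(1) covers languages without a near-unanimity
polymorphism.
\end{example}

\subsection{Hard instances}\label{sec:lower}

We need sparse parity check matrices of the kind used in~\cite{BHR}.

\begin{lemma}\label{lem:matrix}
For every prime $p$ there are $K,\Delta,\eta>0$ such that for all large $m$ there is a
matrix $H$ over $\zZ_p$ with $m$ rows, at most $Km$ columns, at most $\Delta$ nonzero
entries in each row, and the following properties.\\[1mm]
(a) For every nonempty set $X$ of at most $\eta m$ columns, at least two rows have exactly
one nonzero entry in $X$.\\[1mm]
(b) If $\lambda\in\zZ_p^m$ has at least $m/20$ nonzero entries, then $\lambda H$ has more
than $m$ nonzero entries.
\end{lemma}

\begin{proof}
Take $c\in\{6,7\}$ not divisible by $p$, set $\beta=(20p)^{-c}$, and choose an integer $K$
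with $\beta K/8>1+\ln p$. Form $Km$ independent columns, each the sum of $c$ unit vectors
chosen uniformly and independently.

If $\lambda$ is as in~(b), then some nonzero value occupies at least $m/(20p)$ of its
entries. So its product with a random column is nonzero with probability at least $\beta$.
By the Chernoff and union bounds, with probability at least $1-\exp(-m)$ every such
$\lambda$ has a nonzero product with more than $\beta Km/2$ columns.

For a set of $s$ columns, the probability that at least $2s$ of its $cs$ choices repeat an
earlier one is at most $2^{cs}(cs/m)^{2s}$. There are at most $(3Km/s)^s$ such sets. If
$\eta$ is small, the product of these two numbers is at most $5^{-s}$ for all
$s\le\eta m$. So with probability at least $3/4$ every set of $s$ columns,
$1\le s\le\eta m$, chooses at least $cs-4s\ge2$ rows exactly once.

Finally, delete every column that chose a row chosen more than $\Delta$ times in total.
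By Markov's inequality a given column is deleted with probability at most $c^2K/\Delta$.
Choose $\Delta$ so that this is at most $\beta/16$. Then with probability at least $3/4$
at most $\beta Km/4$ columns are deleted. The three events occur together with positive
probability. As $\beta K/4>1$, the remaining matrix is then as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}(2)]
Let $\zB/\theta$ witness a pure edge, and write $[x]$ for the $\theta$-block of $x$. Take
$H$ from Lemma~\ref{lem:matrix}, with $p=2$ in the semilattice case. Let $1_i$ denote the
$i$th unit vector. We first construct constraints, invariant under $\zA_\Gamma$, on
\emph{main} variables ranging over $B$. We also encode every vector $\bu$ indexed by the
columns of $H$ as an assignment to these variables.

\medskip\noindent{\sc Case 1.} The edge is pure affine.

Take a variable $x_v$ for each column $v$, and the constraint $\sum_vH_{iv}[x_v]=0$ on the
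support of each row $i$. Fix a nonzero $o\in\zB/\theta$. The encoding of $\bu$ gives $x_v$
a fixed representative of the block $\bu[v]\cdot o$.

\medskip\noindent{\sc Case 2.} The edge is pure semilattice.

Take variables $x_{v,0},x_{v,1}$ and the constraint $\neg([x_{v,0}]\wedge[x_{v,1}])$ for
each column $v$. For each nonzero row, each enumeration $v_1,\dots,v_t$ of its support,
and all $a_1,\dots,a_t\in\zZ_2$ with sum $0$, add the constraint
\[
[x_{v_1,a_1}]\wedge\dots\wedge[x_{v_{t-1},a_{t-1}}]\ \to\ [x_{v_t,a_t}].
\]
These are Horn clauses, so they are invariant. The encoding of $\bu$ uses fixed
representatives of the two blocks, with $[x_{v,a}]=1$ exactly when $\bu[v]=a$.

\medskip
In both cases the encoding of $\bu$ satisfies the constraints if $H\bu=0$.

\medskip\noindent{\sc Claim.} If $H\bu=1_i$, then every solution differs from the encoding
of $\bu$ in more than $\eta m$ main variables.

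\smallskip
Suppose a solution differs in at most $\eta m$ of them. In Case~1 the vector with entries
$[x_v]-\bu[v]\cdot o$ has at most $\eta m$ nonzero entries and violates exactly one
equation. This contradicts~(a). In Case~2 let $X$ be the set of columns $v$ with
$[x_{v,0}]=[x_{v,1}]=0$, so that $|X|\le\eta m$. If $X$ is nonempty, then some row meets
it exactly once, and a clause of this row is violated. So $X$ is empty, and modulo
$\theta$ the solution encodes a vector $\bu'$ with $H\bu'=0$. Now $\bu-\bu'$
contradicts~(a).

\medskip
Next we pass to an instance of $\CSP(\Gamma)$. Introduce a variable $z_a$ for each
$a\in A$. Replace each constraint $\rho(x_1,\dots,x_t)$ by the following gadget. Its
variables are the maps $\rho\to A$, and a relation of $\Gamma$ is imposed on a tuple of
maps whenever it holds pointwise. Identify the $j$th coordinate map with $x_j$, and the
constant map $a$ with $z_a$. Evaluation at any tuple of $\rho$ is a solution of the
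gadget. Conversely, a solution with $z_a=a$ for all $a$ is an idempotent polymorphism, and
so it maps $(x_1,\dots,x_t)$ into $\rho$. The instance has $O(m)$ variables and
constraints. Give each $z_a$ weight $1/(2|A|)$, and spread the remaining weight evenly
over the main variables. If variables are identified, their weights are added.

Call a row \emph{long} if it has at least three nonzero entries. By~(b), fewer than $m/20$
rows are not long. In a constraint of a long row the coordinate maps are distinct and
nonconstant, so its gadget causes no identifications among the main variables and the
$z_a$. Suppose that $H\bu=0$, or that $H\bu=1_i$ with $i$ long. Then the encoding of $\bu$
extends to a well-defined assignment $\bbf_\bu$: set $z_a=a$, use evaluation in the
gadgets of satisfied constraints, and use a fixed value elsewhere. Each value of
$\bbf_\bu$ depends on at most $\Delta$ entries of $\bu$. If $H\bu=0$, then $\bbf_\bu$ is a
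solution. If $H\bu=1_i$, then by the Claim it is $\ve$-far for
$\ve=\min\{1/(2|A|),\eta/(4K)\}$.

Say that row $i$ is \emph{free} for a set $X$ of columns if $H\bu=1_i$ has a solution
vanishing on $X$. By linear duality, $i$ is not free exactly when $\lambda_i\ne0$ for some
$\lambda$ in the space $W$ of vectors such that $\lambda H$ vanishes outside $X$. Let
$|X|\le m$. By~(b), every member of $W$ has fewer than $m/20$ nonzero entries. A random
member of $W$ is nonzero at each nonfree row with probability at least $1/2$. Hence fewer
than $m/10$ rows are not free, and at least $17m/20$ rows are long and free for $X$.

Consider two distributions. In the first, $\bu$ is a uniform solution of $H\bu=0$. In the
second, $i$ is uniform among the long rows free for $\emptyset$, and $\bu$ is a uniform
solution of $H\bu=1_i$. A tester making at most $m/\Delta$ queries to $\bbf_\bu$ gives a
random decision tree making at most $m$ queries to $\bu$. Take a leaf with query set $X$.
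If $i$ is free for $X$, then translation by a vector vanishing on $X$ shows that the leaf
is equally likely under $H\bu=1_i$ and under $H\bu=0$. Thus its probability in the second
distribution is at least $17/20$ times its probability in the first. The tester therefore
accepts the second distribution with probability at least
$\frac{17}{20}\cdot\frac23>\frac13$, a contradiction.
\end{proof}

\section{Thin edges}\label{sec:thin}

In this section $\zA$ is a finite idempotent algebra without pure edges. Fix
$d_0,\dots,d_\ell$ and their identities as in Lemma~\ref{lem:chain}. All terms below are
built from these $\ell+1$ symbols. Let $\cK$ be the set of all idempotent algebras of this
signature that satisfy the fixed identities and whose universe is a nonempty subset of
$A$. Note that $\cK$ is finite.

\subsection{Thin near-unanimity edges}

Let $\cT\sse\cK$. Consider a term $g(x,y_1,\dots,y_s)$, $s\ge2$, and put
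$e(x,y)=g(x,y,\dots,y)$. We call $g$ a \emph{unified term} for $\cT$ if every algebra in
$\cT$ satisfies
\begin{itemize}
\item[(U1)] $g(x,x,\dots,x,y,x,\dots,x)=x$, with $y$ in any one of the last $s$ positions;
\item[(U2)] $e(x,e(x,y))=e(x,y)$.
\end{itemize}
An ordered pair $ab$ of distinct elements of an algebra in $\cT$ is a \emph{thin edge} for
$g$ if $e(a,b)=b$. For $s=2$, both (U2) and the condition $g(a,b,b)=b$ appear in the
treatment of thin majority edges in~\cite{Bul}. We need in addition that (U1) holds on all
pairs, and we allow larger $s$ to achieve this.

\begin{prop}\label{pro:thin}
If some algebra in $\cT$ has more than one element, then there is a unified term for $\cT$
for which some algebra in $\cT$ has a thin edge.
\end{prop}

\begin{proof}
Let $M$ be the set of binary term operations of the product of the algebras in $\cT$. It
is a finite monoid under $(tu)(x,y)=t(x,u(x,y))$. Its identity is the projection $y$. The
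projection $x$ is a zero, which we denote by $0$, and it differs from $y$. Choose
$e\in M$ with $ee=e\ne0$ so that $U=eMe$ is as small as possible. Then $U$ is a finite
monoid with identity $e$, and its nonunits form an ideal $J$ containing $0$. Let $J^j$ be
the set of products of $j$ elements of $J$, and let $J^0=U$.

\medskip\noindent{\sc Claim 1.} $J^\nu=\{0\}$ for some $\nu\ge1$.

\smallskip
If $e'\in U$ and $e'e'=e'\ne e$, then $e'Me'$ is a subset of $U$ that does not contain
$e$. Hence $e'=0$. It follows that the idempotent power of every nonunit is $0$. In a
product of more than $|J|$ elements of $J$, two initial segments have the same value $t$.
So $t=tu$ for some $u\in J$. Then $t=tu^j$ for all $j$, and $t=0$.

\medskip
Call a ternary term operation $\psi$ \emph{reduced} if $e(x,\psi(x,y,z))=\psi(x,y,z)$.
For reduced $\psi$ and $t,t'\in U$, let $\psi[t,t']$ be the operation
$\psi(x,t(x,y),t'(x,y))$. It belongs to $U$, and $\psi[t,t']u=\psi[tu,t'u]$ for $u\in U$.

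\medskip\noindent{\sc Claim 2.} There is a reduced $\vf$ such that $\vf[0,e]$ and
$\vf[e,0]$ belong to $J$, while $\vf[e,e]$ is a unit.

\smallskip
Let $\psi_i(x,y,z)=e(x,d_i(x,y,z))$, and consider the triples
\[
(\psi_i[0,e],\ \psi_i[e,0],\ \psi_i[e,e]),\qquad 0\le i\le\ell.
\]
The first is $(0,0,0)$, the last is $(e,0,e)$, and consecutive triples differ in at most
one position. So for some $\psi=\psi_i$ the triple contains exactly one unit. If this unit
is in the third position, we are done. Otherwise, exchanging $y$ and $z$ if necessary,
assume it is $\psi[0,e]$. Replacing $\psi$ with $u(x,\psi(x,y,z))$, where $u$ is the
inverse of this unit, we obtain
\[
\psi[0,e]=e,\qquad \psi[e,0]\in J,\qquad \psi[e,e]\in J.
\]
Take the largest $j$ such that $\psi[t,e]\in J$ for some $t\in J^j$, and fix such a $t$.
The number $j$ exists, because $t=e$ works for $j=0$, while nothing works for $j\ge\nu$.
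Put $q=\psi[t,e]$ and
\[
\chi(x,y,z)=\psi(x,t(x,y),z),\qquad \vf(x,y,z)=\chi(x,\chi(x,y,z),z).
\]
Since $\chi[0,e]=e$, we have $\vf[0,e]=\chi[e,e]=q\in J$. For every $u\in U$ we have
$\chi[u,0]=\psi[e,0]\,tu\in J$, and so $\vf[e,0]\in J$. Finally,
$\vf[e,e]=\chi[q,e]=\psi[tq,e]$. As $tq\in J^{j+1}$, this is a unit.

\medskip
Let $u$ be the inverse of $\vf[e,e]$, and define
\begin{align*}
g_1(x,y,z)&=u\bigl(x,\vf(x,e(x,y),e(x,z))\bigr),\\
g_{i+1}(x,\bar y,\bar z)&=g_1\bigl(x,g_i(x,\bar y),g_i(x,\bar z)\bigr).
\end{align*}
Then $g_1(x,y,y)=e(x,y)$, while $g_1(x,x,y)$ and $g_1(x,y,x)$ belong to $J$. By induction,
$g_i(x,y,\dots,y)=e(x,y)$. Also by induction, substituting $y$ for one of the last $2^i$
variables of $g_i$ and $x$ for all the others gives an element of $J^i$. By Claim~1,
$g=g_\nu$ satisfies (U1), and (U2) holds because $ee=e$. Since $e\ne0$, some algebra in
$\cT$ has elements $a,c$ with $b=e(a,c)\ne a$. By (U2), $ab$ is a thin edge.
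\end{proof}

\subsection{Contracting thin edges}

If $ab$ is a thin edge, then the polynomial $e(x,b)$ maps both $a$ and $b$ to $b$. We use
such polynomials to repair an assignment.

Let $V$ be finite and $\bbf\in A^V$. A \emph{$(k,L)$-ladder} for $\bbf$ consists of a
nonempty set $Q\sse A^V$ and sets $\emptyset=D_0\sse D_1\sse\dots\sse D_L\sse V$ with the
following property:
\begin{itemize}
\item[(L)] for every $\bc\in Q$, every $j<L$, and every $T\sse V\setminus D_{j+1}$ with
$|T|\le k$, some member of $Q$ agrees with $\bc$ on $D_j$ and with $\bbf$ on $T$.
\end{itemize}

\begin{theorem}\label{the:repair}
For every $r\ge1$ there are $k$ and $L$, depending only on $\zA$ and $r$, such that the
following holds. If $Q,D_0,\dots,D_L$ is a $(k,L)$-ladder for $\bbf$, then there is
$\bh\in A^V$ that agrees with $\bbf$ outside $D_L$ and satisfies $\pr_T\bh\in\pr_T\Sg Q$
for every $T\sse V$ with $|T|\le r$.
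\end{theorem}

\begin{proof}
For each $\cT\sse\cK$ containing a nontrivial algebra, fix a term given by
Proposition~\ref{pro:thin}. Let $k\ge r$ bound the arities of these terms, and let
$L=(r+1)2^{|\cK|}+2$. By idempotency, (L) passes from $Q$ to $\Sg Q$. So we assume that
$Q$ is a subalgebra. Write $Q_v$ for its projection on $v$. By~(L), $\bbf[v]\in Q_v$ for
all $v\notin D_1$.

By a \emph{polynomial} we mean a map $\pi:A^V\to A^V$ of the form
$\bz\mapsto t(\bz,\bc_1,\dots,\bc_m)$, where $t$ is a term and $\bc_1,\dots,\bc_m\in Q$.
It maps $Q$ into $Q$, and it acts coordinatewise, by maps $\pi_v:A\to A$. It is a
\emph{retraction} if $\pi\pi=\pi$. For a retraction $\pi$, let $\zB_v$ be the algebra with
universe $\pi_v(Q_v)$ and operations $\pi_v\circ d_i$. The identities of
Lemma~\ref{lem:chain} contain no nested operations, and so $\zB_v\in\cK$. For a term $t$,
let $t^\pi$ be the operation on $A^V$ obtained by interpreting each $d_i$ as
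$\pi\circ d_i$. In coordinate $v$, on arguments from $\zB_v$, it acts as the term
operation $t$ of $\zB_v$.

We define $\bh$ in rounds, from the outside in. A \emph{state} consists of an index $b$
with $1\le b<L$, a retraction $\pi$, and the values of $\bh$ outside $D_{b+1}$. It must
satisfy the following condition.
\begin{itemize}
\item[($*$)] For every $T\sse V$ with $|T|\le r$ there is a polynomial $\pi^T$ such that
\begin{align*}
&\pi^T_v=\pi_v&&\text{for }v\in T\cap D_{b+1},\\
&\pi^T_v(\bbf[v])=\pi^T_v(\bh[v])=\bh[v]&&\text{for }v\in T\setminus D_{b+1}.
\end{align*}
\end{itemize}
Initially $b=L-1$, the maps $\pi$ and $\pi^T$ are the identity, and $\bh$ equals $\bbf$
outside $D_L$. With a state we associate the set $\cT=\{\zB_v\mid v\in D_b\}$.

Suppose that $\cT$ contains a nontrivial algebra and that $b\ge r+2$. We describe the next
state. Let $g(x,y_1,\dots,y_s)$ be the term fixed for $\cT$, and $e(x,y)=g(x,y,\dots,y)$.
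The new index is $a=b-r-1$. Put
\[
Y=D_b\setminus D_{a+1},\qquad
\bh[v]=\pi_v(\bbf[v])\quad\text{for }v\in D_{b+1}\setminus D_{a+1}.
\]
Note that $\bh[v]\in\zB_v$ for $v\in Y$.

For $\bc\in Q$ and $X\sse Y$ we define a polynomial $p_{\bc,X}$ by induction on $|X|$. If
$|X|<s$, use~(L) to choose $\bc_X\in Q$ that agrees with $\bc$ on $D_a$ and with $\bbf$ on
$X$, and set
\[
p_{\bc,X}(\bz)=e^\pi(\bz,\pi(\bc_X)).
\]
If $|X|\ge s$, choose distinct $v_1,\dots,v_s\in X$, and set
\[
p_{\bc,X}(\bz)=g^\pi\bigl(\bz,\,p_{\bc,X\setminus\{v_1\}}(\bz),\dots,
p_{\bc,X\setminus\{v_s\}}(\bz)\bigr).
\]
In every coordinate $v$ these polynomials map $\zB_v$ into itself.

\medskip\noindent{\sc Claim 1.} In a coordinate $v\in D_a$ the polynomial $p_{\bc,X}$ acts
on $\zB_v$ as $z\mapsto e(z,\pi_v(\bc[v]))$. In a coordinate $v\in X$ it fixes $\bh[v]$.

\smallskip
For $|X|<s$ this follows from the choice of $\bc_X$ and idempotency. In the induction
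step, the first statement follows from (U2). For the second, evaluate at $\bh[v]$. All but
at most one of the last $s$ arguments of $g^\pi$ are then equal to $\bh[v]$, and (U1)
applies. Both identities hold in $\zB_v$, because $v\in D_b$.

\medskip
Let $E$ be the composition, in any order, of the polynomials $p_{\bc,Y}$ for all
$\bc\in Q$. The new retraction $\pi'$ is a positive power of $E\circ\pi$ such that
$\pi'\pi'=\pi'$. By Claim~1,
\begin{equation}\label{eq:fixed}
\pi'_v(\bbf[v])=\pi'_v(\bh[v])=\bh[v]\qquad\text{for }v\in Y.
\end{equation}

\noindent{\sc Claim 2.} The new state satisfies ($*$).

\smallskip
Let $|T|\le r$. The $r+1$ sets $D_{j+1}\setminus D_j$, $a+1\le j\le b$, are pairwise
disjoint. Fix $j$ such that $T$ misses the corresponding set. By~(L), for each $\bc\in Q$
there is $\tilde\bc\in Q$ that agrees with $\bc$ on $D_j$ and with $\bbf$ on
$T\setminus D_j$.

The expression defining $\pi'(\bz)$ is built from $\pi(\bz)$ and constants $\pi(\bc)$,
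$\bc\in Q$, by applying the operations $\pi\circ d_i$ and $\pi$. In this expression
replace every occurrence of $\pi$ by $\pi^T$, and each of these constants by
$\pi^T(\tilde\bc)$. The constants used inside $\pi^T$ itself are left as they are. Let
$\sigma$ be the resulting polynomial.

If $v\in T\cap D_j$, then $\pi^T_v=\pi_v$ and $\tilde\bc[v]=\bc[v]$, so $\sigma_v=\pi'_v$.
For $v\in D_{a+1}$ this is what ($*$) requires. For $v\in D_j\setminus D_{a+1}$ we have
$v\in Y$, and the requirement follows from~(\ref{eq:fixed}).

Now let $v\in T\setminus D_j$. Then $\pi^T_v$ maps both $\bbf[v]$ and $\bh[v]$ to
$\bh[v]$. For $v\notin D_{b+1}$ this is the old condition ($*$). For $v\in D_{b+1}$ it
holds because $\pi^T_v=\pi_v$, $\pi$ is a retraction, and $\bh[v]=\pi_v(\bbf[v])$. Since
$\tilde\bc[v]=\bbf[v]$, every constant $\pi^T(\tilde\bc)$ has value $\bh[v]$ at $v$. So
does $\pi^T(\bz)$ if $\bz[v]\in\{\bbf[v],\bh[v]\}$. The operations $\pi^T\circ d_i$ and
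$\pi^T$ return $\bh[v]$ when all their arguments are $\bh[v]$. Hence
$\sigma_v(\bbf[v])=\sigma_v(\bh[v])=\bh[v]$, as required.

\medskip\noindent{\sc Claim 3.} No set $\cT$ is associated with two different states of
the process.

\smallskip
Let $\zB'_v$ be the algebras defined by $\pi'$, and let $v\in D_a$. If $\zB_v$ has no thin
edge for $g$, then $e(x,y)=x$ in $\zB_v$ by (U2). By Claim~1, $E$ is then the identity on
$\zB_v$. So $\pi'_v$ agrees with $\pi_v$ on $Q_v$, and $\zB'_v=\zB_v$.

If $\zB_v$ has a thin edge $zz'$, choose $\bc\in Q$ with $\pi_v(\bc[v])=z'$. By Claim~1,
$p_{\bc,Y}$ maps both $z$ and $z'$ to $z'$. A composition of self-maps of a finite set is
injective only if every factor is. So $E$ is not injective on $\zB_v$, and
$|\zB'_v|<|\zB_v|$.

Let $m$ be the largest size of an algebra in $\cT$ that has a thin edge. It follows that
the new set contains no new algebra of size $m$ or more, and that it has lost an algebra
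of size $m$. List the numbers of members of $\cT$ of sizes $|A|,|A|-1,\dots,1$, in this
order. This list decreases lexicographically in every round, which proves the claim.

\medskip
By Claim~3 there are fewer than $2^{|\cK|}$ rounds, and so $b\ge r+2$ throughout. The
process therefore ends in a state where $\zB_v$ has one element for every $v\in D_b$. Let
$\bh[v]$ be this element. For $v\in D_{b+1}\setminus D_b$ let $\bh[v]=\pi_v(\bbf[v])$.
Now $\bh$ is defined everywhere.

Let $|T|\le r$. By~(L) some $\bc\in Q$ agrees with $\bbf$ on $T\setminus D_1$. We check
that the member $\pi^T(\bc)$ of $Q$ agrees with $\bh$ on $T$. At $v\in T\cap D_b$ its
value is $\pi_v(\bc[v])$, the only element of $\zB_v$. At $v\in T\setminus D_b$ we have
$\bc[v]=\bbf[v]$, and $\pi^T_v(\bbf[v])=\bh[v]$ by~($*$).
\end{proof}

\section{Sampling}\label{sec:sampling}

It remains to show that an assignment which passes a random check has a small ladder.
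This step uses no algebra. Let $R\sse A^V$ and $\bbf\in A^V$. A set $S\sse V$ is
\emph{consistent} if $\pr_S\bbf\in\pr_SR$. A \emph{$\delta$-random} set contains each
variable independently with probability~$\delta$.

\begin{prop}\label{pro:ladder}
For all $A$ and $k$ there is a constant $C$ with the following property. Let $|V|=N\ge2$
and $0<\delta<1$, and suppose that a $\delta$-random set is consistent with probability
greater than $1/N$. Then for every $L\ge1$ there is a $(k,L)$-ladder for $\bbf$ with
$Q\sse R$ and
\[
|D_L|\le\Lambda^{L^2},\qquad\text{where }\Lambda=C\delta^{-k}\ln N.
\]
\end{prop}

\begin{proof}
For each consistent $S$ fix $\bc_S\in R$ that agrees with $\bbf$ on $S$. For a family
$\cS$ of consistent sets and a partial assignment $\alpha$, let $\cS_\alpha$ consist of
those $S\in\cS$ for which $\bc_S$ extends $\alpha$. Let $|\alpha|$ be the size of the
domain of $\alpha$, and put $\tau=1/(2|A|N)$. Probabilities refer to a $\delta$-random set
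$S$.

\medskip\noindent{\sc Claim 1.} There is a nonempty family $\cS$ of consistent sets such
that every nonempty $\cS_\alpha$ has probability at least $\tau^{|\alpha|+1}$.

\smallskip
Start with all consistent sets. As long as some $\alpha$ violates the condition, remove
$\cS_\alpha$ from $\cS$. Each $\alpha$ is used at most once. So the total probability
removed is at most $\sum_{s\ge0}(|A|N)^s\tau^{s+1}=2\tau\le1/N$, and some sets remain.

\medskip\noindent{\sc Claim 2.} If $\cS_\alpha$ is nonempty, then there are a set
$F_\alpha\sse V$ of size at most $(\Lambda-1)(|\alpha|+1)$ and a family
$\cS'_\alpha\sse\cS_\alpha$ of at most $\Lambda-1$ sets, such that every
$T\sse V\setminus F_\alpha$ with $|T|\le k$ is contained in a member of $\cS'_\alpha$.

\smallskip
Call $T$ \emph{rare} if $|T|\le k$ and $\Pr(T\sse S\mid S\in\cS_\alpha)<\delta^k/4$. Let
$T_1,\dots,T_m$ be a maximal family of pairwise disjoint rare sets, and let $F_\alpha$ be
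their union. Let $Z$ be the number of the $T_i$ contained in $S$. Conditioned on
$S\in\cS_\alpha$, the expectation of $Z$ is at most $m\delta^k/4$. So $Z\le m\delta^k/2$
with conditional probability at least $1/2$. Without conditioning, $Z$ is a sum of
independent indicators with expectation at least $m\delta^k$. Therefore
\[
\tfrac12\tau^{|\alpha|+1}\le\Pr(Z\le m\delta^k/2)\le\exp(-m\delta^k/8).
\]
This gives
\[
|F_\alpha|\le km\le8k\delta^{-k}\bigl((|\alpha|+1)\ln(1/\tau)+\ln2\bigr),
\]
which is within the stated bound if $C$ is large.

By maximality, no subset of $V\setminus F_\alpha$ is rare. Draw
$t=\lfloor4k\delta^{-k}\ln N\rfloor+1$ sets independently from the conditional
distribution on $\cS_\alpha$. The probability that some $T\sse V\setminus F_\alpha$ with
$|T|\le k$ lies in none of them is at most $N^k(1-\delta^k/4)^t<1$. So a suitable family
$\cS'_\alpha$ exists, and $t\le\Lambda-1$ if $C$ is large.

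\medskip
Now put $D_0=\emptyset$ and $Q_0=\{\bc_S\}$ for some $S\in\cS$. Given $D_j$ and $Q_j$, let
$\alpha$ range over $\pr_{D_j}Q_j$, and define
\[
D_{j+1}=D_j\cup\bigcup_\alpha F_\alpha,\qquad
Q_{j+1}=Q_j\cup\bigcup_\alpha\{\bc_S\mid S\in\cS'_\alpha\}.
\]
Every member of $Q_j$ has the form $\bc_S$ with $S\in\cS$, so Claim~2 applies to each such
$\alpha$. Let $Q=Q_L$.

Each member of $Q_{i+1}$ agrees on $D_i$ with a member of $Q_i$. Hence
$\pr_{D_j}Q=\pr_{D_j}Q_j$ for all $j$. Let $\bc$, $j$, and $T$ be as in~(L), and let
$\alpha=\pr_{D_j}\bc$. Then $T$ misses $F_\alpha$, so $T\sse S$ for some
$S\in\cS'_\alpha$. The assignment $\bc_S\in Q$ agrees with $\bc$ on $D_j$ and with $\bbf$
on $T$. Thus (L) holds. Finally, $|Q_j|\le\Lambda^j$ and
$|D_{j+1}|+1\le\Lambda^{j+1}(|D_j|+1)$. It follows that
$|D_L|\le\Lambda^{L(L+1)/2}\le\Lambda^{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}(1)]
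Let $r\ge2$ bound the arities of the relations in $\Gamma$. Take $k$ and $L$ from
Theorem~\ref{the:repair} for $\zA_\Gamma$ and $r$, and put $\gamma=1/(4kL^2)$. If
$n\le\ve^{-2}$, or if $n$ is below a constant depending on $\Gamma$, the tester reads the
whole assignment. So assume that $n$ is large and $\ve n>\sqrt n$.

We first remove the weights. Add $\lfloor nw(v)\rfloor$ copies of each variable $v$, each
joined to $v$ by an equality constraint. Extend $\bbf$ by giving each copy the value
$\bbf[v]$. The new instance has $N$ variables, where $n\le N\le2n$. Its constraints have
arity at most $r$ and are invariant under $\zA_\Gamma$. Let $R$ be its set of solutions.
If the original assignment is a solution, then $\bbf\in R$. If it is $\ve$-far, then
$\bbf$ differs from every member of $R$ in at least $\ve n$ coordinates.

The tester chooses a $\delta$-random set $S$ of variables of the new instance, where
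$\delta=N^{-\gamma}$. If $|S|>10\delta N$, it accepts without making any queries.
Otherwise it reads $\bbf$ on $S$, and accepts if and only if $S$ is consistent. This
tester is nonadaptive, always accepts solutions, and makes $O(n^{1-\gamma})$ queries.

Suppose that the assignment is $\ve$-far, and yet $S$ is consistent with probability
greater than $1/N$. Proposition~\ref{pro:ladder} gives a $(k,L)$-ladder with $Q\sse R$ and
\[
|D_L|\le N^{1/4}(C\ln N)^{L^2}<\sqrt n<\ve n.
\]
Let $\bh$ be the assignment given by Theorem~\ref{the:repair}. On the scope of each
constraint, $\bh$ agrees with a member of $\Sg Q\sse R$. So $\bh$ satisfies every
constraint. But it differs from $\bbf$ only inside $D_L$, a contradiction.

By Markov's inequality, $|S|>10\delta N$ with probability at most $1/10$. Hence an
$\ve$-far assignment is accepted with probability at most $1/10+1/N<1/3$.
\end{proof}

\end{document}
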